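\documentclass{amsart}
\usepackage{amssymb}

\newcommand\GR{\mathcal G}
\newcommand\RR{\mathbb R}
\newcommand\Ktop{K^{\rm top}}
\newcommand\ran{\operatorname{ran}}
\newcommand\supp{\operatorname{supp}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\begin{document}
\title[Tame groupoids]{Exactness and the Baum--Connes conjecture:
The case of tame groupoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A locally compact groupoid with a Haar system is called ``tame'' if it
is semialgebraic or, more generally, definable in an o-minimal
structure. We prove that every tame groupoid is amenable at infinity,
and hence exact. Its Baum--Connes assembly map is split injective for
all coefficients, and is bijective for a given coefficient algebra as
soon as the assembly maps of the isotropy groups are. In particular,
the Baum--Connes conjecture holds for all tame groupoids. No
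smoothness, linearity or amenability is assumed. The main step is a
coloring theorem, which produces a fiberwise compact space with
solvable stabilizers.
\end{abstract}
\maketitle

\tableofcontents

\section*{Introduction}

Many groupoids of index theory and representation theory are given by
polynomial equations and inequalities. Algebraic families and
degenerations of groups are of this kind, and so are algebraic group
actions and the groupoids obtained from them by deformation to the
normal cone. Indices of invariant elliptic operators lie in the
$K$-theory of the reduced $C^*$-algebra of the groupoid $\GR$. The
Baum--Connes conjecture with coefficients in a $\GR$-algebra $A$
\cite{BCH,Tu1} asserts that the assembly map
$$
  \mu_A:\Ktop_*(\GR;A)\longrightarrow K_*(A\rtimes_r\GR)
$$
is bijective. The conjecture without coefficients is the case
$A=C_0(X)$, where $X$ is the space of units.

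Tu proved the conjecture for amenable and, more generally, a-T-menable
groupoids \cite{Tu2}. Chabert, Echterhoff and Nest proved it, without
coefficients, for a single almost connected group \cite{CEN}. Algebraic
actions of a fixed group also occur in their proof. For families of
simply connected solvable groups, the $K$-theory is computed in
\cite{Ni}. To our knowledge, the conjecture has remained open for real
algebraic groupoids, whose isotropy groups may have property (T) and may
change from point to point.

One cannot in general pass from the isotropy groups to the groupoid.
Higson, Lafforgue and Skandalis \cite{HLS} found a bundle of groups over
a convergent sequence which violates the conjecture, although every
fiber satisfies it with all coefficients. They also found a Lie
groupoid which violates it. The cause is that reduced crossed products
need not preserve exact sequences. (Counterexamples among discrete
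groups were announced recently \cite{OA}.)

We show that this failure does not occur for groupoids definable in an
o-minimal structure, which we call {\em tame}. Every tame groupoid acts
amenably on a fiberwise compact space (Theorem \ref{T.amen}), and is
therefore exact. Its assembly map is always split injective, and
$$
  \text{$\mu_{A_x}$ is bijective for every isotropy group $\GR(x)$}
  \quad\Longrightarrow\quad \text{$\mu_A$ is bijective}
$$
(Theorem \ref{T.main}). It follows that
$$
  \Ktop_*(\GR)\simeq K_*(C_r^*(\GR))
$$
for every tame groupoid (Corollary \ref{C.BC}). Both $X$ and the fibers
of $\GR$ may be singular.

The paper is arranged as follows. Section \ref{S.tame} contains the
definitions and the facts about o-minimal structures that we use. In
Section \ref{S.color} we color a tame groupoid with finitely many
colors, so that multiplication by any element close to a given torsion
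element changes the color. In Section \ref{S.boundary} we take limits of
translates of these colorings. The stabilizers of the limits are
definable and torsion-free, hence solvable, and this gives amenability.
In Section \ref{S.inj} we prove that the assembly map of any groupoid
with such an action, and with a finite dimensional space of units, is
split injective. Section \ref{S.surj} reduces surjectivity to the
isotropy groups.

Several ideas are borrowed. For a single definable group, torsion-free
solvable stabilizers at infinity were found by Peterzil and Starchenko
\cite{PS2}. Amenability at infinity for groupoids, and the fact that it
implies exactness, are due to Anantharaman-Delaroche \cite{AD}. The use
of a convex amenable space to prove injectivity is Higson's \cite{Hi}.
His method was extended to locally compact groups in \cite{CEO} and to
\'etale groupoids in \cite{STY,BP,Mao}. These extensions rely on slices
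for proper actions. We use instead a finite dimensional reduction in
the style of Kuranishi, together with the duality theorem of Emerson and
Meyer \cite{EM}. Stratifying the base and then localizing by
Mayer--Vietoris sequences, as we do in the last section, is a technique
found in \cite{Ni} and \cite{CEN}.

All locally compact spaces below are Hausdorff and second countable, and
all coefficient algebras are separable.

\section{Tame groupoids\label{S.tame}}

Fix an o-minimal expansion of the real field. ``Definable'' will mean
definable in this structure, with parameters. The reader may take it to
mean ``semialgebraic.'' We use cell decomposition and dimension theory
freely \cite{vdD}, as well as the following results.

\begin{enumerate}
\item[(O1)] The members of a definable family of subsets of $\RR$ are
unions of a bounded number of points and intervals \cite[Ch.~3]{vdD}.
\item[(O2)] Given a definable family of nonempty sets, one can definably
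choose a point in each member, the choice depending only on the member
and not on its parameter \cite[Ch.~6]{vdD}.
\item[(O3)] Let $f:Y\to X$ be continuous and definable, and let finitely
many definable subsets of $Y$ be given. Then $X$ has a finite definable
partition such that, over each piece, $f$ is a product projection and
the given subsets are products \cite[Ch.~9]{vdD}.
\item[(O4)] The Hausdorff limits of the members of a bounded definable
family of nonempty compact sets form a definable family
\cite{Br,MS,vdD2,LS}.
\item[(O5)] A decreasing sequence of definable subgroups of a definable
group is eventually constant \cite{Pi}. A torsion-free definable group
is solvable \cite{PS1}.
\end{enumerate}

Let $\GR$ be a groupoid with units $X$, range map $r$ and source map
$s$. We write $\GR^x=r^{-1}(x)$, we denote the isotropy group at $x$ by
$\GR(x)$, and we denote the restriction to an invariant set $F\subset X$
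by $\GR_F$.

A locally compact groupoid $\GR$ with a Haar system $(\lambda^x)$ will
be called {\em tame} if it is a definable subset of some $\RR^N$, with
the induced topology, and if its multiplication and inversion are
definable. The Haar system need not be definable. Its existence implies
that $r$ and $s$ are open. By adding the inverse of the distance to
$\overline\GR\smallsetminus\GR$ as a coordinate, {\em we may and do
assume that $\GR$ is closed in $\RR^N$}.

For example, every Nash groupoid is tame, and so is the set of real
points of a quasi-projective algebraic groupoid whose range map is
smooth. If a tame groupoid acts continuously and definably on a locally
compact definable set, then the transformation groupoid is tame. Each
isotropy group of a tame groupoid is definable, so it has finitely many
connected components.

By (O2), there is a definable map $q:X\to\RR^N$ whose nonempty fibers
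are the orbits. We fix one.

\begin{lemma}\label{L.strata}
There are closed invariant definable sets
$X=X_0\supset X_1\supset\dots\supset X_l=\emptyset$ such that $q$ is
continuous on each $X_i\smallsetminus X_{i+1}$. In particular, the
orbits are locally closed.
\end{lemma}

\begin{proof}
Let $F$ be nonempty, closed, invariant and definable. Let $U$ be the
interior, in $F$, of the set of points of continuity of $q|_F$. The maps
$r,s:\GR_F\to F$ are continuous and open, and $q\circ r=q\circ s$.
Hence $U$ is invariant. Decompose $F$ into cells on which $q$ is
continuous. Then $U$ contains every point of a cell of maximal dimension
that is not in the closure of another cell. Thus
$\dim(F\smallsetminus U)<\dim F$, and we conclude by induction.
\end{proof}

\section{Colorings of a tame groupoid\label{S.color}}

{\em In this section $\GR$ is tame, $x$ is a unit, and $C$ is a
nontrivial finite subgroup of $\GR(x)$.} We write $g_1,\dots,g_N$ for
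the coordinates of $g\in\GR$, and set
$$
  B_k(\rho)=\{g\in\GR:|g-k|<\rho\},\qquad
  W(\rho)=\bigcup_{k\in C,\ k\ne1}B_k(\rho).
$$
A {\em coloring} is a definable map from $\GR$ to a finite set.

We shall encode subsets of the line by words. Let $T=(T_k)_{k\in C}$ be
pairwise disjoint subsets of $\RR$, each a union of at most $\nu$ points
and intervals. Traverse $\RR$ from left to right, record the index of
each set $T_k$ that is met, and delete immediate repetitions. The result
is a word $w(T)$ in the alphabet $C$, of length at most $\nu|C|$. The
group $C$ acts on words by multiplying every letter on the left. If $T'$
is a second such family and $l\in C$, then
\begin{equation}\label{eq.word}
  T_k\subset T'_{lk}\ \text{ for all $k$}\quad\Longrightarrow\quad
  l\cdot w(T)\text{ is a subsequence of }w(T').
\end{equation}
Note also that no element $l\ne1$ fixes a nonempty word.

\begin{lemma}\label{L.color}
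There are $\rho>0$ and a coloring $c$ such that $c(g)\ne c(h)$ whenever
$r(g)=r(h)$ and $g^{-1}h\in W(\rho)$.
\end{lemma}

\begin{proof}
Let $(P_j)$ be the same assertion, restricted to the pairs with
$g_i=h_i$ for $i\le j$. We prove it by descending induction on $j$.
Since $X$ is closed, $W(\rho)$ contains no unit when $\rho$ is small, so
$(P_N)$ holds with $c$ constant.

Suppose that $\rho$ and $c:\GR\to E$ satisfy $(P_{j+1})$. Choose
$\rho_*>0$ such that $a^{-1}b\in W(\rho)$ whenever $a\in B_k(\rho_*)$,
$b\in B_l(\rho_*)$, $k\ne l$ and $r(a)=r(b)$. For $g\in\GR$, $e\in E$,
$k\in C$ and $0<\sigma\le\rho_*$, put
$$
  T^e_k(g,\sigma)=\{h_{j+1}:\ h\in gB_k(\sigma),\ c(h)=e,\
  h_i=g_i\text{ for }i\le j\}.
$$
For fixed $g$, $e$ and $\sigma$ these sets are pairwise disjoint, by
$(P_{j+1})$. By (O1), each is a union of at most $\nu$ points and
intervals, where {\em $\nu$ is independent of $g$ and $\sigma$}. Let
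$w^e(g,\sigma)$ be the corresponding word.

Let $M=\nu|C||E|+2$. Starting from $\sigma_M=\rho_*$ and using the
continuity of the product, choose $0<\sigma_1<\dots<\sigma_M$ such that
\begin{equation}\label{eq.radii}
  B_l(\sigma_m)B_k(\sigma_m)\subset B_{lk}(\sigma_{m+1})
  \qquad(k,l\in C,\ m<M).
\end{equation}
Define a new coloring by
$$
  c'(g)=\big(w^e(g,\sigma_m)\big)_{e\in E,\ 1\le m\le M}.
$$
We claim that $\sigma_1$ and $c'$ satisfy $(P_j)$.

Suppose not. Then there are $g$, $l\ne1$ and $h\in gB_l(\sigma_1)$ with
$c'(g)=c'(h)$ and $g_i=h_i$ for $i\le j$. By \eqref{eq.word}, each word
$w^e(g,\sigma_m)$ is a subsequence of $w^e(g,\sigma_{m+1})$. The sum
over $e$ of the lengths of these words lies between $0$ and $M-2$. Hence
there is $m<M$ such that
$$
  w^e:=w^e(h,\sigma_m)=w^e(g,\sigma_m)=w^e(g,\sigma_{m+1})
  \qquad\text{for all }e.
$$
By \eqref{eq.radii},
$T^e_k(h,\sigma_m)\subset T^e_{lk}(g,\sigma_{m+1})$. So $l\cdot w^e$ is
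a subsequence of $w^e$. The two words have the same length, so they are
equal, and therefore $w^e$ is empty for every $e$. But for $e=c(h)$ the
set $T^e_l(g,\sigma_m)$ contains $h_{j+1}$. This is a contradiction.
\end{proof}

We also need a continuous version.

\begin{lemma}\label{L.partition}
There are a neighborhood $W$ of $C\smallsetminus\{1\}$ in $\GR$ and a
continuous definable map $\theta$ from $\GR$ to a standard simplex such
that, for every $w\in W$ and every $g$ with $s(g)=r(w)$, no coordinate
of $\theta$ is positive at both $g$ and $gw$.
\end{lemma}

\begin{proof}
Take $\rho$ and $c$ from Lemma \ref{L.color}. Let $W=W^{-1}$ be a
compact definable neighborhood of $C\smallsetminus\{1\}$ contained in
$W(\rho)$. Apply (O3) to $r$ and the color classes. This partitions
$\GR$ into finitely many nonempty definable sets
$D=r^{-1}(S)\cap c^{-1}(e)$ such that
$$
  \overline D\cap\GR^y=\overline{D\cap\GR^y}\qquad\text{for }y\in S.
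$$
If $g\in D$ and $w\in W$, then $gw\notin\overline D$. Otherwise
$D\cap\GR^{r(g)}$ would contain a point $h$ so close to $gw$ that
$g^{-1}h\in W(\rho)$. Consequently $D$ is contained in the definable set
$$
  O_D=\{g:\ \operatorname{dist}(g,D)<\operatorname{dist}(gw,D)
  \text{ for all }w\in W\cap\GR^{s(g)}\}.
$$
This set is open because $W$ is compact. It cannot contain both $g$ and
$gw$, because $W=W^{-1}$. We take for $\theta$ the partition of unity
obtained by normalizing the functions
$\min(1,\operatorname{dist}(\,\cdot\,,\GR\smallsetminus O_D))$.
\end{proof}

\section{An amenable boundary\label{S.boundary}}

Let $\GR$ be a locally compact groupoid with a Haar system. We denote
the anchor map of any $\GR$-space by $p$. A {\em Borel approximate mean}
on a Borel $\GR$-space $Z$ is a sequence of Borel families of
probability measures $m_n^z$ on $\GR^{p(z)}$ such that
$$
  \|g\,m_n^z-m_n^{gz}\|\longrightarrow0
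  \qquad\text{whenever }s(g)=p(z).
$$
By a theorem of Renault \cite{Re2}, a locally compact $\GR$-space $Z$
has a Borel approximate mean if, and only if, $\GR\ltimes Z$ is
topologically amenable.

We shall call $Z$ an {\em amenable boundary} if it is locally compact,
$p:Z\to X$ is proper and has a continuous section, and $\GR\ltimes Z$ is
amenable. The section need not be equivariant. In the terminology of
\cite{AD}, a groupoid with an amenable boundary is strongly amenable at
infinity.

\begin{lemma}\label{L.means}
Let a tame groupoid $\GR$ act definably, not necessarily continuously,
on a definable set $B$. The set $B'$ of points with torsion-free
stabilizer is Borel and invariant, and it has a Borel approximate mean.
\end{lemma}

\begin{proof}
Definable sets and maps are Borel, and $B'$ is a countable intersection
of invariant definable sets. Let $S(b)$ be the stabilizer of $b$. It is
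a definable subgroup of $\GR(p(b))$, so it has interior points in its
closure, and hence is closed. For $b\in B'$ it is solvable by (O5), and
therefore amenable.

Give the set of closed subgroups of the isotropy groups its Fell
topology. The map $b\mapsto S(b)$ is Borel, since ``$S(b)$ meets a given
ball'' is a definable condition. One can choose left Haar measures
$\beta^S$ depending continuously on $S$ \cite[\S1]{Re1}. Fix a sequence
$(f_i)$ of nonnegative functions that is dense in $C_c(\GR)^+$ for the
inductive limit topology. If $S$ is amenable, Reiter's condition gives,
for each $n$, an index $i$ such that $f_i\beta^S\ne0$ and the normalized
measure $\nu$ satisfies
$$
  \|k\nu-\nu\|<1/n\qquad\text{for all }k\in S\text{ with }|k|\le n.
$$
For fixed $i$ and $n$ this is an open condition on $S$. Taking the first
such $i$, we obtain probability measures $\nu_n^S$ that depend on $S$ in
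a Borel way.

By (O2), there is a definable map $b\mapsto\gamma_b\in\GR^{p(b)}$ such
that $b_0=\gamma_b^{-1}b$ depends only on the orbit of $b$. Put
$m_n^b=\gamma_b\,\nu_n^{S(b_0)}$. Since
$\gamma_{gb}^{-1}g\gamma_b\in S(b_0)$, this is a Borel approximate mean.
\end{proof}

\begin{theorem}\label{T.amen}
Every tame groupoid has an amenable boundary.
\end{theorem}

\begin{proof}
We first associate a $\GR$-space to any continuous map $\Theta$ from
$\GR$ to a compact metric space $L$. Let $\mathcal F$ be the space of
closed subsets of $\GR\times L$, with the Fell topology. It is compact
and metrizable. Convergence in $\mathcal F$ is Hausdorff convergence
after the point at infinity has been added to each set. For $g\in\GR$,
put
$$
  F(g)=\{(h,\Theta(gh)):h\in\GR^{s(g)}\},
$$
and let $Z(\Theta)$ be the closure of $\{(s(g),F(g)):g\in\GR\}$ in
$X\times\mathcal F$. The projection to $X$ is proper. The section
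$x\mapsto(x,F(x))$ is continuous, because $\Theta$ is continuous and $r$
is open.

If $(x,F)\in Z(\Theta)$, then $F\subset\GR^x\times L$. So $\GR$ acts by
left translation in the first factor, and
$\gamma F(g)=F(g\gamma^{-1})$. This action is continuous. Indeed, if
$\gamma_n\to\gamma$, then a sequence $h_n\in\GR^{s(\gamma_n)}$ converges
to $h$ exactly when $\gamma_nh_n$ converges to $\gamma h$.

By Lemma \ref{L.partition} and the Lindel\"of property, there is a
sequence of pairs $(W_i,\theta_i)$ as in that lemma such that the
interiors of the $W_i$ cover all nontrivial torsion elements of all
isotropy groups. (If there is no torsion, take $W_i$ empty and
$\theta_i$ constant.) Let
$$
  \Theta_m=(\theta_1,\dots,\theta_m),\qquad Z_m=Z(\Theta_m),\qquad
  Z=Z(\theta_1,\theta_2,\dots).
$$
Forgetting coordinates gives continuous equivariant maps
$Z\to Z_{m+1}\to Z_m$. We denote the image of $z\in Z$ in $Z_m$ by
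$z_m$. It remains to construct a Borel approximate mean on $Z$.

We claim that, for $i\le m$, no interior point $k$ of $W_i$ fixes a
point $(x,F)$ of $Z_m$. Write $(x,F)=\lim(s(g_n),F(g_n))$. We may assume
that $\Theta_m(g_n)$ has a limit $t$, and then $(x,t)\in F$. If $kF=F$,
then $(k,t)\in F$. So there are $h_n\to k$ with
$\Theta_m(g_nh_n)\to t$. For large $n$, we have $h_n\in W_i$, and some
coordinate of $\theta_i$ is positive at both $g_n$ and $g_nh_n$. This
contradicts Lemma \ref{L.partition} and proves the claim.

Next, embed the Euclidean spaces containing $X$ and $F(g)$ in spheres,
and apply (O4) to the compact sets $\{s(g)\}\times(F(g)\cup\{\infty\})$
formed with $\Theta_m$. After discarding the limits whose first
coordinate is at infinity, we find that the points of $Z_m$ form a
definable family. By (O2), they can be parametrized bijectively by a
definable set $B_m$. The induced action of $\GR$ on $B_m$ is definable.
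The parametrization is Borel, because meeting a given ball is a
definable condition. Being a Borel bijection of standard Borel spaces,
it is a Borel isomorphism. By Lemma \ref{L.means}, the set $Z'_m$ of
points of $Z_m$ with torsion-free stabilizer is Borel and has a Borel
approximate mean.

For $z\in Z$, the stabilizers of $z_1,z_2,\dots$ form a decreasing
sequence of definable groups. By (O5) it is eventually constant, and by
the claim its eventual value is torsion-free. Let $m(z)$ be the first
$m$ for which $z_m\in Z'_m$. This function is Borel and invariant. On
the set where it equals $m$, pull back the approximate mean of $Z'_m$.
Together these give a Borel approximate mean on $Z$.
\end{proof}

Given an amenable boundary $Z$ of any groupoid $\GR$, let $P$ be the
space of probability measures on $Z$ that are carried by a single fiber,
with the weak topology. It is a locally compact $\GR$-space, proper over
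$X$, with nonempty convex fibers. The measures $\int m_n^z\,d\omega(z)$,
$\omega\in P$, form a Borel approximate mean, by dominated convergence.
Hence $\GR\ltimes P$ is amenable. For a $\GR$-algebra $A$, we denote by
\begin{equation}\label{eq.iota}
  \iota:A\longrightarrow A_P:=A\otimes_{C_0(X)}C_0(P)
\end{equation}
the natural embedding into the pull-back of $A$ to $P$.

\begin{corollary}\label{C.exact}
A groupoid with an amenable boundary, and in particular a tame groupoid,
is exact: the functor $A\mapsto A\rtimes_r\GR$ preserves short exact
sequences.
\end{corollary}

\begin{proof}
We recall the argument from \cite{AD}. Let $J\subset A$ be an invariant
ideal, and suppose that $a\in A\rtimes_r\GR$ vanishes in
$(A/J)\rtimes_r\GR$. Pull-backs and full crossed products preserve exact
sequences, and the full and reduced crossed products by $\GR\ltimes P$
agree \cite{ADR}. So $\iota(a)\in J_P\rtimes_r\GR$. If $(e_n)$ is an
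approximate unit of $J$, then $\iota(e_na)\to\iota(a)$. Since $\iota$ is
isometric on reduced crossed products, $a=\lim e_na$ lies in
$J\rtimes_r\GR$.
\end{proof}

\section{The assembly map: Injectivity\label{S.inj}}

\noindent{\bf Assumption.} {\em In this section, $\GR$ is any locally
compact groupoid with a Haar system whose space of units has finite
covering dimension.}

\medskip
We use the equivariant Kasparov theory of Le Gall \cite{LG}. Recall that
$\Ktop_*(\GR;B)$ is the inductive limit of the groups
$KK^\GR_*(C_0(Y),B)$ over the $\GR$-compact subsets $Y$ of the universal
proper $\GR$-space \cite{Tu1}. Thus every proper $\GR$-compact space $Y$
gives a map $KK^\GR_*(C_0(Y),B)\to\Ktop_*(\GR;B)$, and these maps are
compatible with equivariant maps of such spaces.

By a {\em proper $\GR$-manifold} we mean a proper $\GR$-space $M$ with
charts $U\times\RR^n$ over open sets $U\subset X$, such that the changes
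of charts and the action are smooth along the fibers, with jointly
continuous derivatives. Let $TM$ be its vertical tangent bundle. The
second duality theorem of Emerson and Meyer \cite{EM} states that, for
every $\GR$-algebra $B$,
\begin{equation}\label{eq.EM}
  \varinjlim_{Y\subset M}KK^\GR_*(C_0(Y),B)\simeq
  K_*\big((C_0(TM)\otimes_{C_0(X)}B)\rtimes\GR\big),
\end{equation}
where $Y$ runs through the $\GR$-compact subsets of $M$. The universal
proper space need not be a $\GR$-manifold, so we need the following
lemma.

\begin{lemma}\label{L.chart}
Every point of a proper $\GR$-space $Y$ has an invariant open
neighborhood that admits a continuous equivariant map to a proper
$\GR$-manifold.
\end{lemma}

\begin{proof}
The continuous field $L^2(\GR^x,\lambda^x)\otimes\ell^2$ is separable,
has infinite dimensional fibers, and has a finite dimensional base. It
is therefore trivial \cite{DD}. We identify it with $X\times H$, and
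regard $H$ as a real Hilbert space. Each $g\in\GR$ then acts as an
orthogonal operator on $H$, and $(g,\xi)\mapsto g\xi$ is continuous.
Approximation by compactly supported sections shows that
\begin{equation}\label{eq.decay}
  \langle g\xi,\eta\rangle\longrightarrow0\quad\text{as }g\to\infty,
\end{equation}
uniformly when $r(g)$, $s(g)$, $\xi$ and $\eta$ stay in compact sets.

Let $y_0\in Y$ lie over $x_0$, and let $K\subset\GR(x_0)$ be its
stabilizer, which is compact. Averaging a nonnegative function over $K$
gives a $K$-fixed unit vector $\xi_0$. Choose an injective positive
compact operator $Q$ on $H$, a function $\varphi\ge0$ in $C_c(X)$ with
$\varphi(x_0)>0$, and a smooth function $\beta:\RR\to[0,1]$ equal to $0$
on $(-\infty,1/4]$ and to $1$ on $[1/2,\infty)$. Put
$$
  Q_{x,\xi}=\int_{\GR^x}\varphi(s(g))\,\beta(\langle\xi,g\xi_0\rangle)\,
  gQg^{-1}\,d\lambda^x(g).
$$
The integrand is norm continuous. By \eqref{eq.decay}, it is supported
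in a fixed compact set when $x$ stays in a compact set and $\xi$ stays
in a ball of radius $1/8$. Thus $Q_{x,\xi}$ is an equivariant family of
positive compact operators. It is smooth in $\xi$, with derivatives that
are norm continuous in $(x,\xi)$. Its derivative in $\xi$ is a norm
convergent integral of linear maps of rank one, so it is a compact
linear map from $H$ to the space of operators.

Let $\mathcal B$ be the set of $K$-fixed vectors with
$\|\xi-\xi_0\|\le1/8$. For $\xi\in\mathcal B$, the operators
$Q_{x_0,\xi}$ commute with $K$ and form a relatively compact set. They
dominate a fixed injective positive operator, namely the integral over a
small neighborhood of the unit $x_0$. By Dini's theorem, there is a
continuous function $f:[0,\infty)\to[0,1]$, vanishing near $0$, such
that
$$
  \|f(Q_{x_0,\xi})\xi_0-\xi_0\|\le1/8\qquad(\xi\in\mathcal B).
$$
The map $\xi\mapsto f(Q_{x_0,\xi})\xi_0$ from $\mathcal B$ to itself is
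continuous and has relatively compact image. By Schauder's theorem, it
has a fixed point $\xi_1$.

For $\epsilon>0$ outside the spectrum of $Q_{x,\xi}$, let
$\Pi^\epsilon_{x,\xi}$ be the spectral projection for
$(\epsilon,\infty)$. It has finite rank. Put
$$
  \sigma_\epsilon(x,\xi)=(1-\Pi^\epsilon_{x,\xi})\xi.
$$
The derivative $D\sigma_\epsilon$ in $\xi$ is a compact perturbation of
the identity. At a zero of $\sigma_\epsilon$, its range lies in
$\ker\Pi^\epsilon$. Since $f$ vanishes near $0$, we have
$\sigma_\delta(x_0,\xi_1)=0$ for some $\delta>0$. For $\epsilon<\delta$
we have $\sigma_\epsilon=(1-\Pi^\epsilon)\sigma_\delta$, and therefore
$$
  D\sigma_\epsilon=(1-\Pi^\epsilon)D\sigma_\delta
  \qquad\text{at }(x_0,\xi_1).
$$
The range of $D\sigma_\delta$ is closed and has finite codimension.
Since $Q_{x_0,\xi_1}$ is injective, we can fix $\epsilon$ so small that
$\ran D\sigma_\delta+\ran\Pi^\epsilon=H$ at this point. Then
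$D\sigma_\epsilon$ maps onto $\ker\Pi^\epsilon$ there. Let $n$ be the
rank of $\Pi^\epsilon_{x_0,\xi_1}$.

Let $M$ be the set of pairs $(x,\xi)$, with $\xi\ne0$, at which
$\Pi^\epsilon$ is defined and has rank $n$, $\sigma_\epsilon$ vanishes,
and $D\sigma_\epsilon$ maps onto $\ker\Pi^\epsilon$. This set is
invariant and contains $(x_0,\xi_1)$. By the implicit function theorem,
with $x$ as a continuous parameter, $M$ is locally a graph
$(x,v+\psi(x,v))$ over the $n$-dimensional kernel of
$D\sigma_\epsilon$. Here $\psi$ is smooth in $v$, with jointly
continuous derivatives. The coordinates $v$ are linear functions of
$\xi$, so the changes of charts and the action have the required
smoothness. The action is proper by \eqref{eq.decay}. Thus $M$ is a
proper $\GR$-manifold.

If $(x,\xi)$ is close to $(x_0,\xi_1)$, then $\xi$ has a unique nearest
point in the fiber $M_x$, and this point depends continuously on
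$(x,\xi)$. Indeed, only points of a small chart can compete, and there
the squared distance is strictly convex in $v$. Choose $a\ge0$ in
$C_c(Y)$ with $\int a(g^{-1}y_0)\,d\lambda^{x_0}(g)=1$, and put
$$
  \Psi(y)=\int a(g^{-1}y)\,g\xi_1\,d\lambda^{p(y)}(g).
$$
This map is continuous and equivariant. Let the support of $a$ be a
sufficiently small neighborhood of $y_0$. By properness, only elements
close to $K$ then contribute to $\Psi(y_0)$, so $\Psi(y_0)$ is close to
$\xi_1$. Hence the nearest point to $\Psi(y)$ in $M_{p(y)}$ is defined
and continuous on an open neighborhood $V$ of $y_0$. By uniqueness, it
is defined and equivariant on $\GR V$. It is continuous there because
the action map $\GR\times_XV\to\GR V$ is open.
\end{proof}

\begin{lemma}\label{L.vanish}
Let $B$ be a $\GR$-algebra such that
$(C_0(T)\otimes_{C_0(X)}B)\rtimes\GR$ has zero $K$-theory for every
proper $\GR$-space $T$. Then $\Ktop_*(\GR;B)=0$.
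\end{lemma}

\begin{proof}
Let $Y$ be proper and $\GR$-compact. By Lemma \ref{L.chart}, there are
an invariant partition of unity $\phi_1,\dots,\phi_n$ on $Y$ and
equivariant maps $f_i:\supp\phi_i\to M_i$ to proper $\GR$-manifolds. For
a nonempty set $I\subset\{1,\dots,n\}$, let $M_I$ be the fiber product
over $X$ of the $M_i$, $i\in I$, and let $\Delta^I$ be the simplex with
vertex set $I$.

A {\em system} $Y_\bullet$ will be a family of $\GR$-compact subsets
$Y_I\subset M_I$ such that $Y_I$ projects into $Y_J$ whenever
$J\subset I$. The systems form a directed set under inclusion. For each
$I$, the sets $Y_I$ that occur are cofinal among the $\GR$-compact
subsets of $M_I$. So \eqref{eq.EM} and the hypothesis give
\begin{equation}\label{eq.zero}
  \varinjlim_{Y_\bullet}KK^\GR_*(C_0(Y_I),B)=0.
\end{equation}

Glue the spaces $Y_I\times\Delta^I$ along the projections
$Y_I\times\Delta^J\to Y_J\times\Delta^J$. These maps are proper, so the
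result $|Y_\bullet|$ is locally compact, proper and $\GR$-compact. Let
$|Y_\bullet|^k$ be the union of the pieces with $|I|\le k+1$. There are
extensions
$$
  0\to\bigoplus_{|I|=k+1}C_0(Y_I\times\RR^k)\to C_0(|Y_\bullet|^k)
  \to C_0(|Y_\bullet|^{k-1})\to0.
$$
They have equivariant, $C_0(X)$-linear, completely positive contractive
sections: extend a function linearly along the rays of $\Delta^I$, with
the value $0$ at the barycenter. They therefore induce six term exact
sequences in $KK^\GR(\,\cdot\,,B)$, natural in $Y_\bullet$. Passing to
the limit, we obtain from \eqref{eq.zero}, by induction on $k$, that
$$
  \varinjlim_{Y_\bullet}KK^\GR_*(C_0(|Y_\bullet|),B)=0.
$$

Now choose a system in which $Y_I$ contains the image of
$\bigcap_{i\in I}\supp\phi_i$ under $(f_i)_{i\in I}$. The maps $f_i$,
with the $\phi_i$ as barycentric coordinates, define a continuous
equivariant map $Y\to|Y_\bullet|$. The image of any class in
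$KK^\GR_*(C_0(Y),B)$ vanishes after the system is enlarged. Hence that
class vanishes in $\Ktop_*(\GR;B)$.
\end{proof}

\begin{theorem}\label{T.inj}
Suppose that $\GR$ has an amenable boundary. Let $A$ be a $\GR$-algebra,
and let $B$ be the mapping cone of the embedding \eqref{eq.iota}. Then
$\mu_A$ is split injective. It is bijective if, and only if,
$K_*(B\rtimes_r\GR)=0$.
\end{theorem}

\begin{proof}
Let $z:X\to Z$ be a continuous section of the boundary. Let $T$ be a
proper $\GR$-space, with cutoff function $c$. Then
$$
  t\longmapsto\int c(g^{-1}t)\,\delta_{g\,z(s(g))}\,d\lambda^{p(t)}(g)
$$
is a continuous equivariant map $T\to P$. Since the fibers of $P$ are
convex, the projection $T\times_XP\to T$ is a proper equivariant
homotopy equivalence over $T$. So $\iota$ becomes an equivariant
homotopy equivalence after tensoring with $C_0(T)$, and $B$ satisfies
the hypothesis of Lemma \ref{L.vanish}. By that lemma and the exact
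sequence of a mapping cone, the left vertical arrow in the commutative
square
$$
\begin{array}{ccc}
  \Ktop_*(\GR;A)&\xrightarrow{\ \mu_A\ }&K_*(A\rtimes_r\GR)\\[1mm]
  \downarrow&&\downarrow\\
  \Ktop_*(\GR;A_P)&\xrightarrow{\ \mu_{A_P}\ }&K_*(A_P\rtimes_r\GR)
\end{array}
$$
is bijective.

Because $P\to X$ is proper, the lower arrow is identified with the
assembly map of $\GR\ltimes P$ with coefficients in $A_P$
\cite[Lemma 4.1]{STY}. This groupoid is amenable, so that map is
bijective by Tu's theorem \cite{Tu2}. It follows that $\mu_A$ is split
injective, and that it is bijective exactly when the right vertical
arrow is. The latter condition is equivalent to
$K_*(B\rtimes_r\GR)=0$.
\end{proof}

\section{The assembly map: Surjectivity\label{S.surj}}

The following localization principle is well known; compare \cite{CEN}.
We include the proof because our fields need not be continuous.

\begin{lemma}\label{L.fibers}
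If all fibers of a $C_0(\RR^N)$-algebra $D$ have zero $K$-theory, then
$K_*(D)=0$.
\end{lemma}

\begin{proof}
Regard $D$ as a $C([0,1]^N)$-algebra with zero fibers over the boundary.
By projecting onto one coordinate and using induction on $N$, we reduce
to $N=1$. For $a<b<c$, the Mayer--Vietoris sequence and the vanishing of
$K_*(D_b)$ give
$$
  K_*(D_{[a,c]})\simeq K_*(D_{[a,b]})\oplus K_*(D_{[b,c]}).
$$
By repeated bisection, a nonzero class in $K_*(D)$ would remain nonzero
on a decreasing sequence of closed intervals $I_n$ shrinking to a point
$t$. This is impossible, since
$\varinjlim K_*(D_{I_n})=K_*(D_t)=0$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{T.main}
Let $\GR$ be a tame groupoid and $A$ a $\GR$-algebra. Then
$$
  \mu_A:\Ktop_*(\GR;A)\longrightarrow K_*(A\rtimes_r\GR)
$$
is split injective. It is bijective if, for every unit $x$, the group
$\GR(x)$ satisfies the Baum--Connes conjecture with coefficients in
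$A_x$. Moreover, $\GR$ satisfies the conjecture with all coefficients
if, and only if, all its isotropy groups do.
\end{theorem}

\begin{proof}
Split injectivity follows from Theorems \ref{T.amen} and \ref{T.inj}.
Let $Z$, $P$ and $B$ be as in those theorems.

The fiber $Z_x$ is an amenable boundary for the group $\GR(x)$. To see
this, use (O2) to choose a definable section $\tau$ of the map $s$ from
$\GR^x$ onto the orbit of $x$. The map $h\mapsto h\,\tau(s(h))^{-1}$
from $\GR^x$ to $\GR(x)$ is Borel and $\GR(x)$-equivariant, and we push
the approximate mean forward along it. Furthermore, $B_x$ is the mapping
cone of $A_x\to A_x\otimes C(P_x)$. Theorem \ref{T.inj}, applied to the
group $\GR(x)$, therefore gives
\begin{equation}\label{eq.fiber}
  \mu_{A_x}\text{ is bijective}\quad\Longleftrightarrow\quad
  K_*(B_x\rtimes_r\GR(x))=0.
\end{equation}

For a locally closed invariant set $U\subset X$, let $B_U$ denote the
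corresponding subquotient of $B$. If $O$ is the orbit of $x$, then
$\GR_O$ is a transitive locally compact groupoid, so it is equivalent to
$\GR(x)$ \cite{MRW}. By the equivalence theorem for reduced crossed
products \cite{SW},
\begin{equation}\label{eq.Morita}
  K_*(B_O\rtimes_r\GR_O)\simeq K_*(B_x\rtimes_r\GR(x)).
\end{equation}

Assume that every $\mu_{A_x}$ is bijective. Let
$U=X_i\smallsetminus X_{i+1}$ be one of the strata of Lemma
\ref{L.strata}. The continuous invariant map $q:U\to\RR^N$ makes
$B_U\rtimes_r\GR_U$ a $C_0(\RR^N)$-algebra. By exactness (Corollary
\ref{C.exact}), its fiber at $t$ is $B_O\rtimes_r\GR_O$, where
$O=U\cap q^{-1}(t)$ is either empty or an orbit. By \eqref{eq.fiber},
\eqref{eq.Morita} and Lemma \ref{L.fibers}, we get
$K_*(B_U\rtimes_r\GR_U)=0$. Exactness also gives the extensions
$$
  0\to B_U\rtimes_r\GR_U\to B_{X_i}\rtimes_r\GR_{X_i}
  \to B_{X_{i+1}}\rtimes_r\GR_{X_{i+1}}\to0.
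$$
Descending induction on $i$ yields $K_*(B\rtimes_r\GR)=0$. So $\mu_A$ is
bijective, by Theorem \ref{T.inj}.

Conversely, suppose that $\GR$ satisfies the conjecture with all
coefficients, and let $A'$ be a $\GR(x)$-algebra. The equivalence of
$\GR(x)$ with $\GR_O$ gives a $\GR_O$-algebra $A$ with $A_x=A'$, which
we regard as a $\GR$-algebra. Then $B=B_O$, and
$K_*(B_O\rtimes_r\GR_O)=0$ by Theorem \ref{T.inj}. By \eqref{eq.Morita}
and \eqref{eq.fiber}, the map $\mu_{A'}$ is bijective.
\end{proof}

\begin{corollary}\label{C.BC}
Every tame groupoid satisfies the Baum--Connes conjecture:
$$
  \Ktop_*(\GR)\simeq K_*(C_r^*(\GR)).
$$
More generally, $\mu_A$ is bijective provided that, for each unit $x$,
either $A_x$ is the algebra of compact operators on a Hilbert space, or
$\GR(x)$ has the Haagerup property.
\end{corollary}

\begin{proof}
The groups $\GR(x)$ have finitely many components. An almost connected
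group satisfies the conjecture with coefficients in the compact
operators on a separable Hilbert space, for every action \cite{CEN}. A
group with the Haagerup property satisfies it with all coefficients
\cite{HK}. Now apply Theorem \ref{T.main}.
\end{proof}

{\em Observations.} No definability or continuity condition is imposed
on the field of algebras $A_x$. In particular, Corollary \ref{C.BC}
covers all equivariant Dixmier--Douady twists.

Theorem \ref{T.main} does not decide the conjecture with arbitrary
coefficients for a group such as $SL_3(\RR)$, which is itself a tame
groupoid. It shows that any counterexample with coefficients among tame
groupoids already occurs for one of the isotropy groups. By the example
of \cite{HLS} recalled in the Introduction, this is false without
tameness, even for bundles of groups.

\end{document}
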